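\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[bookmarks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{thmA}{Theorem 3.1}
\newtheorem*{thmB}{Theorem 3.2}
\newtheorem*{thmC}{Theorem 4.1}
\newtheorem*{bcetheorem}{Theorem (Barbosa-do Carmo-Eschenburg \cite{BCE})}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\intS}{\int_\Sigma}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Id}{Id}

\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\numberwithin{corollary}{section}
\numberwithin{equation}{section}

\begin{document}
\title[A Weighted Bochner Formula and Isoperimetry]{A Weighted Bochner Formula and the Isoperimetric Problem in Rank One Symmetric Spaces}
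\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study hypersurfaces $\Sigma$ of constant mean curvature in the complex, quaternionic and octonionic hyperbolic spaces. The holonomy of the ambient space determines a one form on $\Sigma$, and this form satisfies a Bochner formula. Integrating the formula against a weight gives a sharp lower bound for the potential of the Jacobi operator $L$.

We use this bound to estimate the first two eigenvalues of $L$, and we find that a closed immersed $\Sigma$ of index one is a geodesic sphere. The argument allows the singularities of isoperimetric boundaries. It follows that, in every rank one symmetric space of non-compact type and for every volume, geodesic balls are the only isoperimetric regions. This proves the Gromov-Ros conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

A set $\Omega$ of finite positive volume in a Riemannian manifold is an isoperimetric region if
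$$ \Per(\Omega) \leq \Per(E) \quad \text{whenever} \quad |E| = |\Omega|. $$
In real hyperbolic space these regions are the geodesic balls, by symmetrization \cite{Schmidt}. The other rank one symmetric spaces of non-compact type have no reflections in hypersurfaces, and their geodesic spheres are not umbilic. The Gromov-Ros conjecture asserts that their isoperimetric regions are geodesic balls all the same \cite{Gromov, RosIso}.

Throughout, $M$ is one of $\mathbb CH^n$, $\mathbb HH^n$ with $n \geq 2$, or $\mathbb OH^2$, scaled to have sectional curvature in $[-4,-1]$. We write $\dim M = m+1$, we let $q = 1,3,7$ in the three cases, and we put $p = m-q$. Then $p \geq 2$ and $\Ric = -(m+3q)$. Our curvature convention is $R(X,Y,Z,W) = \la [\nabla_X,\nabla_Y] Z - \nabla_{[X,Y]}Z, W\ra$, so that sectional curvatures are $R(X,Y,Y,X)$.

For a hypersurface $\Sigma$ with unit normal $N$ we set $AX = \nabla_X N$ and $H = \tr A$. We identify symmetric endomorphisms with symmetric bilinear forms, and we extend those of $T\Sigma$ to $TM$ by zero on $N$. The indices $\{i,j,k,l\}$ refer to an orthonormal frame of $T\Sigma$, the indices $\{a,b\}$ to one of $TM$, and repeated indices are summed. The Jacobi operator and its quadratic form are
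$$ Lu = \triangle u + (|A|^2 + \Ric(N,N))u, \qquad Q(u) = \intS |\nabla u|^2 - (|A|^2+\Ric(N,N))u^2. $$
A hypersurface of constant mean curvature is stable if $Q(u) \geq 0$ for all compactly supported $u$ with $\intS u = 0$. For closed $\Sigma$ we list the eigenvalues of $-L$ as $\eta_0 < \eta_1 \leq \dots$, and the index is the number of negative ones. Stability implies $\eta_1 \geq 0$.

For $0<t<1$ define
$$ h(t) = \frac mt + qt, \qquad \lambda(t) = \frac{(1-t^2)(m-qt^2)}{t^2}. $$
These are the values of $H$ and of $|A|^2 + \Ric(N,N)$ on the geodesic sphere of radius $r$, where $t = \tanh r$. The function $h$ decreases from $\infty$ to $m+q$. We will see that the hypersurfaces we consider have $|H| > m+q$. We choose $N$ so that $H>0$, and we define $\tau \in (0,1)$ by $h(\tau) = H$.

Several partial results on the conjecture are known. Geodesic spheres are stable \cite{BCE}. Silini showed that balls minimize among Hopf-symmetric sets \cite{Silini1}, and that they minimize among sets with $C^1$-close boundary and for small volumes \cite{Silini2}. We know of no earlier proof for all volumes in any of the spaces $M$. For the recent solutions of the isoperimetric problem in Heisenberg groups, which we do not use, see \cite{CKL1, CKL2, EM}.

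Our method is related to the use of one forms in stability problems. Harmonic one forms were used for this purpose by Palmer \cite{Palmer}, Ros \cite{Ros2006} and Torralbo-Urbano \cite{TU}. A similar scheme is that of McGonagle \cite{McG} for self-shrinkers. There, the Bochner formula for a Gaussian harmonic one form is integrated against a weight. This forces a lower bound on $A$ and an upper bound on the lowest eigenvalue of $L$. Ambient coordinates supply the test functions, and in the compact case the formula is combined with an identity for $|x|^2$.

Our argument differs from this scheme in two ways. First, a competitor of the sphere need not have any cohomology, so we take the form from the holonomy of $M$ instead. In $\mathbb CH^n$ it is $\la JN, \cdot\ra$, which is co-closed but not closed. Its Bochner formula is a case of Yano's formula \cite{Yano}, a standard tool for real hypersurfaces of complex space forms. The version we need for all $M$ is of the type considered by Walczak \cite{Walczak}. Second, our test functions are the coordinates $x^a$ of the position in the ball model of $M$, and our weight is $|x|^2$. Testing with centered coordinates and applying a Minkowski formula is due to Reilly \cite{Reilly} and Heintze \cite{Heintze}. Centered coordinates in rank one spaces were used by Santhanam \cite{Santhanam}.

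The first section contains the Bochner formula. Let $Z$ be the difference between $A$ and the second fundamental form of the tangent geodesic sphere with the same mean curvature. The expansion of $|A|^2$ has a term linear in $Z$, and this term has no sign. The Bochner formula trades it for quadratic terms and the divergence of a one form $\alpha$. By Corollary 1.1,
$$ |A|^2 + \Ric(N,N) \geq \lambda(\tau) + (1-\kappa)|Z|^2 + 2\kappa|\alpha|^2 - \kappa \diverg \alpha, $$
where $\kappa \in (0,1)$ depends only on $M$ and $H$.

The second section estimates $Q$ on the coordinate functions. By Lemma 2.3, for every choice of origin,
$$ \sum_a Q(x^a) \leq -(1-\kappa)\intS \Big[ p\Big(1-\frac{|x|}{\tau}\Big)^2 + |x|^2|Z|^2 \Big]. $$

The third section applies these estimates to closed hypersurfaces. We first bound the curvature and the lowest eigenvalue.

\begin{thmA}
Let $\Sigma$ be a closed connected two-sided hypersurface of constant mean curvature immersed in $M$. Then
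$$ \eta_0 \leq -\frac{1}{|\Sigma|}\intS \big(|A|^2 + \Ric(N,N)\big) \leq -\lambda(\tau). $$
The second inequality is an equality only if $\Sigma$ is a geodesic sphere.
\end{thmA}

We then bound the next eigenvalue.

\begin{thmB}
Let $\Sigma$ be a closed connected two-sided hypersurface of constant mean curvature immersed in $M$. Then $\eta_1 \leq 0$, and equality holds only if $\Sigma$ is a geodesic sphere. In particular, if $\Sigma$ is stable or has index one, then it is a geodesic sphere.
\end{thmB}

This extends the following classification to the remaining rank one spaces of non-compact type.

\begin{bcetheorem}
A closed stable hypersurface of constant mean curvature immersed in a simply connected space of constant curvature is a geodesic sphere.
\end{bcetheorem}

The fourth section deals with isoperimetric regions, whose boundaries may be singular when $\dim M \geq 8$. It contains our main result.

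\begin{thmC}
Let $E \subset M$ be a set of finite perimeter with $0<|E|<\infty$, and let $B$ be a geodesic ball with $|B| = |E|$. Then
$$ \Per(E) \geq \Per(B). $$
Equality holds if and only if $E$ is a geodesic ball up to a set of measure zero.
\end{thmC}

\noindent {\bf Remark:} Together with the classical case of real hyperbolic space, Theorem 4.1 is the Gromov-Ros conjecture in full. We make no claim about the compact duals of these spaces.


\section{The Bochner Formula}

We recall the structure of the curvature of $M$; see \cite[\S 19]{Mostow}. The tensor $R$ is parallel, and the isometry group is transitive on unit tangent vectors. Each unit vector $e$ lies in a $(q+1)$-dimensional subspace of the tangent space, its complex, quaternionic or octonionic line. Let $\Pi_e$ be the orthogonal projection onto this line. Then $\Pi_{e'} = \Pi_e$ for every unit vector $e'$ in the line, and
\begin{equation}\label{eq:jacobi}
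R(X,e,e,Y) = -\la X,Y\ra + 4\la X,e\ra\la Y,e\ra - 3\la \Pi_e X,Y\ra .
\end{equation}
For a symmetric tensor $B$ on a tangent space of $M$, define the symmetric tensor $\T B$ by
\begin{equation}\label{eq:T}
B_{ab}R(X,e_a,e_b,Y) = -(\tr B)\la X,Y\ra + 4B(X,Y) - 3(\T B)(X,Y).
\end{equation}
The operator $\T$ is linear, and it is self-adjoint by the symmetries of $R$. By \eqref{eq:jacobi} we have $\T(e\otimes e) = \Pi_e$.

\begin{lemma}\label{lem:T}
We have $\T \Pi_e = (q+1)\Pi_e$ and $\T \Id = (q+1)\Id$. The operator $\T$ is positive semi-definite. For orthonormal vectors $N,Y$ and any symmetric $B$,
\begin{equation}\label{eq:CS}
2\,(\T B)(N,Y)^2 \leq \la \T B, B\ra .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Pi_e$ as the sum of $e'\otimes e'$ over an orthonormal basis of the line of $e$. Each term is sent to $\Pi_e$, which gives the first formula. The second is \eqref{eq:T} with $B = \Id$ and $\Ric = -(m+3q)$. The tensors $e\otimes e$ span the symmetric tensors, so $\T^2 = (q+1)\T$. Since $\T$ is self-adjoint, it is positive semi-definite.

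Let $C = \frac12(N\otimes Y + Y\otimes N)$, and let $K \leq -1$ be the sectional curvature of the plane spanned by $N$ and $Y$. Evaluating \eqref{eq:T} for $C$ on the pair $(N,Y)$ gives $-K/2 = 2 - 3(\T C)(N,Y)$. Hence
$$ \la \T C, C\ra = (\T C)(N,Y) = \frac{4+K}{6} \leq \frac12 . $$
Since $(\T B)(N,Y) = \la \T B, C\ra$, inequality \eqref{eq:CS} is the Cauchy-Schwarz inequality for the form $\la \T \cdot,\cdot\ra$.
\end{proof}

Now let $\Sigma$ be a two-sided hypersurface. The tensor $P = \Pi_N - N\otimes N$ is the projection onto a $q$-dimensional subspace of $T\Sigma$.

\begin{definition}
The one form $\alpha$ on $\Sigma$ is given by $\alpha(Y) = (\T A)(N,Y)$.
\end{definition}

By \eqref{eq:jacobi}, the geodesic sphere of radius $r$ with outward normal $N$ has principal curvatures $2\coth 2r$ on the image of $P$ and $\coth r$ on its complement. With $t = \tanh r$, its second fundamental form is therefore
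$$ A_t = \frac1t(\Id - N\otimes N) + tP. $$
This formula also defines a tensor $A_t$ along any $\Sigma$. We have $\tr A_t = h(t)$ and $|A_t|^2 - (m+3q) = \lambda(t)$. Lemma \ref{lem:T} gives $\T P = q\Pi_N$ and
\begin{equation}\label{eq:TA}
\T A_t = \frac{q+1}{t}\Id + \Big(qt - \frac1t\Big)\Pi_N .
\end{equation}
In particular $(\T A_t)(N,Y) = 0$ for tangent $Y$, so $\alpha = 0$ on geodesic spheres.

For a symmetric tensor $B$ on $T\Sigma$, put
$$ \F(B) = \la \T B,B\ra - |B|^2 + \la B^2,P\ra - (\tr B)\la B,P\ra . $$
Using \eqref{eq:TA}, for every $t$ we find
\begin{equation}\label{eq:FA}
\F(A_t) = \Big(\frac1t - qt\Big)\Big(h(t) - q\Big(\frac1t+t\Big)\Big) - \frac{p}{t^2} = -pq .
\end{equation}

\begin{lemma}\label{lem:bochner}
On any two-sided hypersurface $\Sigma$ in $M$,
$$ \diverg \alpha = pq + \F(A). $$
\end{lemma}

\begin{proof}
By \eqref{eq:T} we have $-3\alpha(Y) = A_{ij}R(N,e_i,e_j,Y)$. Work at a point where the frame $\{e_i\}$ is parallel for the connection of $\Sigma$. There $\nabla_{e_k}e_i = -A_{ki}N$ and $\nabla_{e_k}N = A_{kl}e_l$. Since $R$ is parallel and $R(N,N,\cdot,\cdot)=0$,
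\begin{align*}
-3\diverg\alpha ={}& (\nabla_kA_{ij})R(N,e_i,e_j,e_k) + A_{ij}A_{kl}R(e_l,e_i,e_j,e_k)\\
& - A_{ij}A_{kj}R(N,e_i,N,e_k) - HA_{ij}R(N,e_i,e_j,N).
\end{align*}
The Codazzi equation is $\nabla_kA_{ij} - \nabla_jA_{ik} = R(e_k,e_j,N,e_i)$. So the first term equals
$$ -\frac12\sum_{i,j,k}R(N,e_i,e_j,e_k)^2 . $$
The isometry group is transitive on unit vectors, so this is a constant depending only on $M$. Call it $-3c$. By \eqref{eq:T} and \eqref{eq:jacobi}, the other three terms, with their signs, are
$$ -H^2 + 4|A|^2 - 3\la \T A,A\ra, \qquad -|A|^2 - 3\la A^2,P\ra, \qquad H^2 + 3H\la A,P\ra. $$
Adding, we obtain $\diverg\alpha = c + \F(A)$. On a geodesic sphere $\alpha = 0$, so \eqref{eq:FA} shows that $c = pq$.
\end{proof}

\noindent {\bf Remark:} In $\mathbb CH^n$ we have $\T B = B + JBJ^{-1}$. The field $\xi = JN$ is tangent to $\Sigma$ and divergence free, and $\alpha$ is dual to $-\nabla^\Sigma_\xi\xi$. Lemma \ref{lem:bochner} is then the Bochner formula
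$$ \diverg(\nabla^\Sigma_\xi\xi) = \Ric^\Sigma(\xi,\xi) + \tr(\nabla^\Sigma\xi\circ\nabla^\Sigma\xi). $$

Suppose now that $H = h(\tau)$ is constant, with $0<\tau<1$. Define
$$ Z = A - A_\tau, \qquad \kappa = \frac{2\tau^2}{m-q\tau^2}. $$
Then $\tr Z = 0$. Since $m - q\tau^2 > p \geq 2$, we have
\begin{equation}\label{eq:kappa}
0 < \kappa < \tau^2 < 1 .
\end{equation}

\begin{corollary}\label{cor:potential}
If $\Sigma$ has constant mean curvature $H = h(\tau)$, then
$$ |A|^2 + \Ric(N,N) \geq \lambda(\tau) + (1-\kappa)|Z|^2 + 2\kappa|\alpha|^2 - \kappa\diverg\alpha . $$
\end{corollary}

\begin{proof}
Let $z = \la Z,P\ra$. Since $Z$ is traceless, $\la A_\tau,Z\ra = \tau z$, and so
\begin{equation}\label{eq:expand}
|A|^2 + \Ric(N,N) = \lambda(\tau) + 2\tau z + |Z|^2 .
\end{equation}
By \eqref{eq:TA}, the part of $\F(A_\tau+Z)$ that is linear in $Z$ is
$$ 2\Big(q\tau-\frac1\tau\Big)z - 2\tau z + 2\Big(\frac1\tau+\tau\Big)z - Hz = -\Big(\frac m\tau - q\tau\Big)z = -\frac{2\tau}{\kappa}z . $$
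Hence Lemma \ref{lem:bochner} and \eqref{eq:FA} give
$$ 2\tau z = \kappa\big(\la \T Z,Z\ra - |Z|^2 + \la Z^2,P\ra - \diverg\alpha\big). $$
Substitute this in \eqref{eq:expand}. The term $\la Z^2,P\ra$ is non-negative. By \eqref{eq:TA} we have $\alpha = (\T Z)(N,\cdot)$ on $T\Sigma$, so $\la \T Z,Z\ra \geq 2|\alpha|^2$ by \eqref{eq:CS}.
\end{proof}


\section{\texorpdfstring{$Q(x^a)$ for the Coordinate Functions $x^a$}{Q(x) for the Coordinate Functions}}

To treat closed hypersurfaces and isoperimetric boundaries together, we isolate the properties that we use.

\begin{definition}
A non-empty two-sided immersed hypersurface $\Sigma$ of constant mean curvature is admissible if it has bounded image and finite area, if $\intS|A|^2<\infty$, and if $\intS\diverg X = 0$ for every $C^1$ tangent field $X$ with $|X|\in L^2(\Sigma)$ and $\diverg X\in L^1(\Sigma)$.
\end{definition}

Closed hypersurfaces of constant mean curvature are admissible. Fix an origin $o\in M$ and let $\rho$ be the distance from $o$. Define $x : M\to T_oM$ by
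$$ x(\exp_o(\rho\,\omega)) = (\tanh\rho)\,\omega, \qquad |\omega| = 1. $$
This is a smooth map onto the unit ball. Its components in an orthonormal basis are $x^a$. From now on
$$ t = |x| = \tanh\rho, \qquad \nu = \la\nabla\rho,N\ra . $$
The function $\nu$ is defined on $\Sigma$ away from $o$, hence almost everywhere.

\begin{lemma}\label{lem:grad}
On any hypersurface, $\sum_a|\nabla^\Sigma x^a|^2 \leq t^2\lambda(t)$.
\end{lemma}

\begin{proof}
Let $\Pi = \Pi_{\nabla\rho}$. In polar coordinates, $\exp_o$ stretches the directions of the unit sphere that lie in the line of $\omega$ by $\sinh\rho\cosh\rho$. It stretches the directions orthogonal to that line by $\sinh\rho$. Also $dt/d\rho = 1-t^2$. So $dx$ multiplies lengths by $1-t^2$ on the image of $\Pi$, and by $\sqrt{1-t^2}$ on its kernel. That is,
$$ |dx(X)|^2 = (1-t^2)\big(|X|^2 - t^2|\Pi X|^2\big). $$
The trace of $\Pi$ over $T\Sigma$ is $q+1-|\Pi N|^2\geq q$. The trace of the right side over $T\Sigma$ is therefore at most $(1-t^2)(m-qt^2) = t^2\lambda(t)$.
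\end{proof}

Next we need a Minkowski inequality.

\begin{lemma}\label{lem:mink}
Let $\Sigma$ be admissible and let $g$ be a positive smooth function on $[0,1)$. Put
$$ \chi = t\,g(t), \qquad \beta = 2t^2g(t) - t(1-t^2)g'(t). $$
Then
$$ \intS \chi\,\big(h(t) - H\nu\big) \leq \intS (1-\nu^2)\beta . $$
\end{lemma}

\begin{proof}
Let $X = \chi\nabla\rho = g(t)\nabla\log\cosh\rho$. This field is $C^1$ on $M$, because $\nabla\log\cosh\rho$ is smooth and vanishes at $o$. Admissibility, applied to the tangential part of $X$, gives $\intS\diverg_\Sigma X = H\intS\chi\nu$.

The Hessian of $\rho$ has trace $h(t)$. It vanishes on $\nabla\rho$, and its other eigenvalues are $1/t$ and $1/t+t$. Thus $\nabla^2\rho(N,N)\leq(1/t+t)(1-\nu^2)$, and
\begin{align*}
\diverg_\Sigma X &= (1-t^2)(g+tg')(1-\nu^2) + \chi\big(h(t) - \nabla^2\rho(N,N)\big)\\
&\geq \chi h(t) - (1-\nu^2)\big((1+t^2)g - (1-t^2)(g+tg')\big)\\
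&= \chi h(t) - (1-\nu^2)\beta. \qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor:H}
An admissible hypersurface has $|H| > m+q$.
\end{corollary}

\begin{proof}
Take $g = 1/(1-t^2)$. Then $\beta = 0$, so $\intS\chi\,(h(t)-|H|)\leq0$. Away from $o$ we have $\chi>0$ and $h(t)>m+q$.
\end{proof}

So, after replacing $N$ by $-N$ if necessary, $H = h(\tau)$ for a unique $\tau\in(0,1)$. The following lemma is the main estimate.

\begin{lemma}\label{lem:main}
Let $\Sigma$ be admissible. For every origin $o\in M$,
$$ \sum_a Q(x^a) \leq -(1-\kappa)\intS\Big[p\Big(1-\frac t\tau\Big)^2 + t^2|Z|^2\Big]. $$
\end{lemma}

\begin{proof}
We integrate Corollary \ref{cor:potential} against the smooth weight $t^2 = |x|^2$. We have $|\alpha|\leq C|A|$, and $|\diverg\alpha|\leq C(1+|A|^2)$ by Lemma \ref{lem:bochner}. So admissibility applies to $t^2\alpha$, and
$$ -\intS t^2\diverg\alpha = \intS\alpha(\nabla^\Sigma t^2). $$
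Since $|\nabla^\Sigma t^2| = 2t(1-t^2)\sqrt{1-\nu^2}$, completing the square gives
$$ 2t^2|\alpha|^2 + \alpha(\nabla^\Sigma t^2) \geq -\tfrac12(1-t^2)^2(1-\nu^2). $$
Together with Lemma \ref{lem:grad}, this yields
$$ \sum_aQ(x^a) \leq \intS\Big[t^2\big(\lambda(t)-\lambda(\tau)\big) + \frac\kappa2(1-t^2)^2(1-\nu^2) - (1-\kappa)t^2|Z|^2\Big]. $$

Put $y = t/\tau$ and $s = t\tau$. We apply Lemma \ref{lem:mink} with
$$ g(t) = 2\,\frac{m-qs^2}{m-qs}. $$
Note that $g\geq2$, since $0\leq s<1$. We get
$$ \sum_aQ(x^a)\leq\intS\big[G - (1-\kappa)t^2|Z|^2\big], $$
where
\begin{align*}
G ={}& t^2\big(\lambda(t)-\lambda(\tau)\big) - \chi\big(h(t)-H\big)\\
& - \chi H(1-\nu) + (1-\nu^2)\Big(\beta+\frac\kappa2(1-t^2)^2\Big).
\end{align*}
It remains to show that $G\leq-(1-\kappa)p(1-y)^2$ wherever $t>0$.

From $\lambda(t) = m/t^2 - (m+q) + qt^2$ and $H = h(\tau)$ we have
$$ t^2\big(\lambda(t)-\lambda(\tau)\big) = (1-y^2)(m-qs^2), \qquad t\big(h(t)-H\big) = (1-y)(m-qs). $$
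So the first line of $G$ is
\begin{equation}\label{eq:line1}
(m-qs^2)\big(1-y^2-2(1-y)\big) = -(m-qs^2)(1-y)^2 \leq -p(1-y)^2 .
\end{equation}

For the second line, we use $m-qs^2\geq m-qs\geq p\geq2$ to estimate
$$ -\frac{g'}{g} = \tau\Big(\frac{2qs}{m-qs^2}-\frac{q}{m-qs}\Big)\leq\frac{\tau q(2s-1)}{m-qs}\leq\frac q2 . $$
Hence
$$ \frac\beta\chi = 2t-(1-t^2)\frac{g'}{g}\leq 2t+q(1-t). $$
On the other hand $H/2>(m+q)/2 = p/2+q\geq1+q$. Therefore
$$ \frac H2-\frac\beta\chi\geq 1-t+(q-1)t\geq1-t . $$
We also have $1-\nu\geq\frac12(1-\nu^2)$ and $\chi\geq2t$. So the second line of $G$ is at most
\begin{equation}\label{eq:line2}
(1-\nu^2)\Big(\frac\kappa2(1-t^2)^2-2t(1-t)\Big).
\end{equation}

If $y\geq1/2$, then $\kappa/2\leq\tau/2\leq t$ by \eqref{eq:kappa}. Since $(1-t^2)^2\leq2(1-t)$, the quantity \eqref{eq:line2} is non-positive. If $y<1/2$, then $p(1-y)^2\geq1/2$, and \eqref{eq:line2} is at most $\kappa/2\leq\kappa p(1-y)^2$. In both cases, adding \eqref{eq:line1} gives $G\leq-(1-\kappa)p(1-y)^2$.
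\end{proof}

Finally, we choose the origin by the usual center of mass argument.

\begin{lemma}\label{lem:center}
Let $\Sigma$ be admissible and let $u$ be a bounded positive continuous function on $\Sigma$. There is an origin $o$ for which $\intS ux^a = 0$ for all $a$.
\end{lemma}

\begin{proof}
The function $o\mapsto\intS u\log\cosh d(o,\cdot)$ is smooth and tends to infinity as $o$ does. So it has a minimum. Its gradient at $o$ is $-\intS ux$, where $x$ is formed with the origin $o$.
\end{proof}


\section{Applications to Closed Hypersurfaces}

\begin{theorem}
Let $\Sigma$ be a closed connected two-sided hypersurface of constant mean curvature immersed in $M$. Then
$$ \eta_0 \leq -\frac{1}{|\Sigma|}\intS \big(|A|^2 + \Ric(N,N)\big) \leq -\lambda(\tau). $$
The second inequality is an equality only if $\Sigma$ is a geodesic sphere.
\end{theorem}

\begin{proof}
The first inequality comes from the test function $1$. The second is the integral of Corollary \ref{cor:potential}, which applies by Corollary \ref{cor:H}.

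If equality holds in the second, then $Z = 0$. Let $\tanh r = \tau$ and consider the map $\exp(-rN):\Sigma\to M$. Its differential is given by Jacobi fields along the normal geodesics. Up to parallel transport, it is $\cosh r - (\sinh r)A$ on the kernel of $P$ and $\cosh2r - \frac12(\sinh2r)A$ on the image of $P$. Both vanish because $A = A_\tau$. So the map is constant, and $\Sigma$ is immersed in a geodesic sphere of radius $r$. The immersion is a covering and $m\geq3$, so it is a diffeomorphism.
\end{proof}

Since $\lambda(\tau)>0$, the index of such a hypersurface is at least one. We now show that it is at least two unless $\Sigma$ is a sphere.

\begin{theorem}
Let $\Sigma$ be a closed connected two-sided hypersurface of constant mean curvature immersed in $M$. Then $\eta_1 \leq 0$, and equality holds only if $\Sigma$ is a geodesic sphere. In particular, if $\Sigma$ is stable or has index one, then it is a geodesic sphere.
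\end{theorem}

\begin{proof}
Let $u>0$ be an eigenfunction for $\eta_0$, and choose the origin by Lemma \ref{lem:center}. Each $x^a$ is then orthogonal to $u$. By Lemma \ref{lem:main},
$$ \eta_1\intS t^2\leq\sum_aQ(x^a)\leq-(1-\kappa)p\intS\Big(1-\frac t\tau\Big)^2 . $$
So $\eta_1\leq0$. If $\eta_1 = 0$, then $t = \tau$ on $\Sigma$. Thus $\Sigma$ is immersed in a geodesic sphere centered at $o$, and as before the immersion is a diffeomorphism.
\end{proof}


\section{Applications to Isoperimetric Regions}

We use the following standard facts.

\smallskip
\noindent(a) If the isometry group of a complete Riemannian manifold has compact quotient, then isoperimetric regions exist for every volume less than the total volume, and they are bounded \cite{MorganBook, Ritore}. This applies to $M$, which is homogeneous.

\smallskip
\noindent(b) After a change on a set of measure zero, the boundary of an isoperimetric region $\Omega\subset M$ is a disjoint union $\Sigma\cup S$. Here $\Sigma$ is a smooth embedded hypersurface of area $\Per(\Omega)$, and $S$ is a closed set of Hausdorff dimension at most $m-7$, empty if $m<7$ \cite{MorganReg}.

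\smallskip
\noindent(c) The mean curvature of $\Sigma$ for the outward normal is one constant on all components, and $Q(u)\geq0$ for every Lipschitz $u$ with compact support in $\Sigma$ and $\intS u = 0$ \cite{BCE, MR}. By the monotonicity formula, $|\Sigma\cap B_r|\leq Cr^m$ for all small balls $B_r$.

\smallskip
The singular set is removed by the cut-off argument of Sternberg-Zumbrun \cite{SZ} and Morgan-Ritor\'e \cite{MR}. We include the details.

\begin{lemma}\label{lem:sing}
The regular part $\Sigma$ of the boundary of an isoperimetric region in $M$ is admissible. If $f\in C^\infty(M)$ and $\intS f = 0$, then $Q(f)\geq0$.
\end{lemma}

\begin{proof}
The set $S$ is compact and has zero $(m-2)$-dimensional Hausdorff measure. Given a small $\delta>0$, cover $S$ by finitely many balls $B_{r_i}$ centered on $S$ with $\sum r_i^{m-2}<\delta$. For each ball take a function with values in $[0,1]$ that is $0$ on $B_{r_i}$, is $1$ outside $B_{2r_i}$, and has Lipschitz constant $1/r_i$. Let $\phi_\delta$ be the minimum of these functions, or $\phi_\delta = 1$ if $S$ is empty. Then $\phi_\delta$ has compact support in $\Sigma$, and $\phi_\delta\to1$ pointwise on $\Sigma$ as $\delta\to0$. By (c),
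$$ \intS|\nabla\phi_\delta|^2\leq C\sum r_i^{m-2}\leq C\delta . $$

Fix $\psi\in C_0^\infty(\Sigma)$ with $\intS\psi = 1$. For $f\in C^\infty(M)$, the function
$$ f_\delta = \phi_\delta f - \Big(\intS\phi_\delta f\Big)\psi $$
has mean zero, so $Q(f_\delta)\geq0$. Taking $f = 1$ bounds $\intS|A|^2f_\delta^2$ independently of $\delta$. By Fatou's lemma, $|A|^2$ is integrable outside the support of $\psi$, and hence on $\Sigma$. Now suppose $\intS f = 0$. Then $f_\delta\to f$ pointwise and boundedly, and $\nabla f_\delta\to\nabla f$ in $L^2$. So $Q(f) = \lim Q(f_\delta)\geq0$.

Last, let $X$ be a $C^1$ tangent field with $|X|\in L^2$ and $\diverg X\in L^1$. Then
$$ \Big|\intS\phi_\delta\diverg X\Big| = \Big|\intS\la\nabla\phi_\delta,X\ra\Big|\leq\sqrt{C\delta}\,\|X\|_{L^2}. $$
Letting $\delta\to0$ gives $\intS\diverg X = 0$. The other conditions for admissibility follow from (a), (b) and (c).
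\end{proof}

\begin{theorem}
Let $E \subset M$ be a set of finite perimeter with $0<|E|<\infty$, and let $B$ be a geodesic ball with $|B| = |E|$. Then
$$ \Per(E) \geq \Per(B). $$
Equality holds if and only if $E$ is a geodesic ball up to a set of measure zero.
\end{theorem}

\begin{proof}
By (a) there is an isoperimetric region of volume $|E|$. Balls of equal volume are congruent, so it is enough to show that every isoperimetric region $\Omega$ is a ball.

Let $\Sigma$ be the regular part of $\partial\Omega$. It is admissible by Lemma \ref{lem:sing}. Choose the origin by Lemma \ref{lem:center} with $u = 1$, so that $\intS x^a = 0$ for all $a$. Lemmas \ref{lem:sing} and \ref{lem:main} give
$$ 0\leq\sum_aQ(x^a)\leq-(1-\kappa)p\intS\Big(1-\frac t\tau\Big)^2 . $$
Hence $\Sigma$ lies in the geodesic sphere $\{t = \tau\}$. The perimeter measure of $\Omega$ is carried by $\Sigma$, so the characteristic function of $\Omega$ is constant almost everywhere on each of the connected open sets $\{t<\tau\}$ and $\{t>\tau\}$. Since $0<|\Omega|<\infty$, we conclude that $\Omega = \{t<\tau\}$ up to a set of measure zero.
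\end{proof}

In the complex case the inequality has a closed form.

\begin{corollary}
Let $E\subset\mathbb CH^n$ have finite perimeter and volume $V\in(0,\infty)$. Then
$$ \Per(E)^2\geq4n^2V^2\Big(1+\frac{\pi}{(n!\,V)^{1/n}}\Big), $$
with equality only for geodesic balls.
\end{corollary}

\begin{proof}
The ball of radius $r$ has volume $V = \frac{\pi^n}{n!}\sinh^{2n}r$ and perimeter $2nV\coth r$. Eliminate $r$ and apply Theorem 4.1.
\end{proof}


\begin{thebibliography}{99}

\bibitem{BCE} J. L. Barbosa, M. do Carmo and J. Eschenburg, \emph{Stability of hypersurfaces of constant mean curvature in Riemannian manifolds}, Math. Z. 197 (1988), 123--138.

\bibitem{CKL1} W.-C. Chen, W.-T. Kao and C.-K. Lien, \emph{The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632.

\bibitem{CKL2} W.-C. Chen, W.-T. Kao and C.-K. Lien, \emph{The isoperimetric inequality in higher-dimensional Heisenberg groups}, arXiv:2610.03905.

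\bibitem{EM} J. M. Espinar and P. Mira, \emph{The isoperimetric problem in the Riemannian Heisenberg $3$-space}, arXiv:2611.08309.

\bibitem{Gromov} M. Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999.

\bibitem{Heintze} E. Heintze, \emph{Extrinsic upper bounds for $\lambda_1$}, Math. Ann. 280 (1988), 389--402.

\bibitem{McG} M. McGonagle, \emph{Gaussian harmonic forms and two-dimensional self-shrinkers}, arXiv preprint, March 2012.

\bibitem{MorganBook} F. Morgan, \emph{Geometric Measure Theory: A Beginner's Guide}, 5th ed., Academic Press, 2016.

\bibitem{MorganReg} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003), 5041--5052.

\bibitem{MR} F. Morgan and M. Ritor\'e, \emph{Isoperimetric regions in cones}, Trans. Amer. Math. Soc. 354 (2002), 2327--2339.

\bibitem{Mostow} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.

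\bibitem{Palmer} B. Palmer, \emph{Index and stability of harmonic Gauss maps}, Math. Z. 206 (1991), 563--566.

\bibitem{Reilly} R. C. Reilly, \emph{On the first eigenvalue of the Laplacian for compact submanifolds of Euclidean space}, Comment. Math. Helv. 52 (1977), 525--533.

\bibitem{Ritore} M. Ritor\'e, \emph{Isoperimetric Inequalities in Riemannian Manifolds}, Progress in Mathematics 348, Birkh\"auser, 2023.

\bibitem{RosIso} A. Ros, \emph{The isoperimetric problem}, in Global Theory of Minimal Surfaces, Clay Math. Proc. 2, Amer. Math. Soc., 2005, 175--209.

\bibitem{Ros2006} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. 74 (2006), 69--92.

\bibitem{Santhanam} G. Santhanam, \emph{A sharp upper bound for the first eigenvalue of the Laplacian of compact hypersurfaces in rank-1 symmetric spaces}, Proc. Indian Acad. Sci. Math. Sci. 117 (2007), 307--315.

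\bibitem{Schmidt} E. Schmidt, \emph{Beweis der isoperimetrischen Eigenschaft der Kugel im hyperbolischen und sph\"arischen Raum jeder Dimensionenzahl}, Math. Z. 49 (1943), 1--109.

\bibitem{Silini1} L. Silini, \emph{Approaching the isoperimetric problem in $H^m_{\mathbb C}$ via the hyperbolic log-convex density conjecture}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem{Silini2} L. Silini, \emph{Quantitative $C^1$-stability of spheres in rank one symmetric spaces of non-compact type}, arXiv preprint, 2023.

\bibitem{SZ} P. Sternberg and K. Zumbrun, \emph{On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint}, Comm. Anal. Geom. 7 (1999), 199--220.

\bibitem{TU} F. Torralbo and F. Urbano, \emph{Compact stable constant mean curvature surfaces in the Berger spheres}, arXiv:0906.1439.

\bibitem{Walczak} P. Walczak, \emph{An integral formula for a Riemannian manifold with two orthogonal complementary distributions}, Colloq. Math. 58 (1990), 243--252.

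\bibitem{Yano} K. Yano, \emph{On harmonic and Killing vector fields}, Ann. of Math. 55 (1952), 38--45.

\end{thebibliography}

\end{document}
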